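\documentclass[a4paper]{scrartcl}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Vo}{V_{\mathrm{o}}}
\newcommand{\Ve}{V_{\mathrm{e}}}
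\newcommand{\Gnc}{G_{\mathrm{nc}}}
\newcommand{\Gc}{G_{\mathrm{c}}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\Jd}{Jd}
\DeclareMathOperator{\Mg}{Mg}

\begin{document}

\title{Proper affine actions with reductive linear part: a necessary and sufficient criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a connected reductive real linear group with noncompact derived group, acting linearly on a vector space~$V$. We determine exactly when $G \ltimes V$ has a subgroup that acts properly discontinuously on~$V$ and has Zariski-dense linear part. For semisimple~$G$, we show that Smilga's sufficient condition is also necessary, as he conjectured. For reductive~$G$, exactly one further family of representations occurs; it includes an example in dimension~$7$.
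\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

A group $\Gamma$ acting on a real vector space~$V$ by affine maps acts \emph{properly discontinuously} (or simply \emph{properly}) if each compact set $Q \subset V$ meets $\gamma Q$ for only finitely many $\gamma \in \Gamma$. Auslander's conjecture~\cite{Aus64} predicts that such a group is virtually solvable when the quotient is compact. Milnor~\cite{Mil77} asked whether compactness is needed, and Margulis~\cite{Mar83} showed that it is, by making a nonabelian free group act properly on~$\R^3$ with linear part Zariski-dense in $\SO(2,1)$.

It is then natural to ask which linear groups can take the place of $\SO(2,1)$. Abels, Margulis and Soifer \cite{AMS02, AMS11} settled the case of the standard representation of $\SO(p,q)$. Smilga treated adjoint representations in~\cite{Smi16}. In~\cite{Smi18} he gave a sufficient condition for all ``non-swinging'' irreducible representations of semisimple groups, and in~\cite{Smi22} he removed the non-swinging hypothesis. With the notation recalled below, his condition is:
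\begin{equation}
\label{eq:star}
\tag{$*$}
w_0 \text{ acts nontrivially on the space } V^L \text{ of $L$-fixed vectors.}
\end{equation}
He conjectured in~\cite{Smi22} that for semisimple groups \eqref{eq:star} is also necessary. In~\cite{Smi20} he proved this for irreducible representations under two extra hypotheses: that the representation is non-swinging, and that $L$ acts trivially on the zero restricted weight space. That paper also poses the classification problem for arbitrary real algebraic groups.

We prove the conjecture in full, and we solve the classification problem for all connected reductive groups.

\subsection{Basic notations}

Throughout, $G$ is the identity component (in the usual topology) of the group of real points of a reductive real algebraic group, and $\rho$ is an algebraic representation of~$G$ on a finite-dimensional real vector space~$V$. This covers all representations of connected semisimple linear Lie groups. We do not require $\rho$ to be irreducible or faithful. We assume that the derived group $G' := [G,G]$ is noncompact.

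Fix a Cartan involution~$\theta$ of~$G$, with maximal compact subgroup~$K$. We use the following standard objects (see~\cite{Kna96}).
\begin{itemize}
\item $D$ is the identity component of the center of~$G$. It is the product of a compact torus and of its split part $S = \exp \fs$. We have $G = G'D = (\Gnc \Gc) \times S$, where $\Gnc$ is the product of the noncompact simple factors and $\Gc$ is the largest compact connected normal subgroup.
\item $\fa$ is a Cartan subspace \emph{of the derived algebra}~$\mathfrak{g}'$, compatible with~$\theta$, and $A := \exp \fa$. We choose an open Weyl chamber $\fa^{++}$, with closure~$\fa^+$. The groups $N^+$ and~$N^-$ correspond to the positive and negative restricted roots. The Jordan projection is $\Jd: G' \to \fa^+$.
\item $M$ and $L$ are the centralizers of~$\fa$ in~$K$ and in~$G$, so that $L = M \times A \times S$. We put $L' := L \cap G'$.
\item $w_0$ is the longest element of the restricted Weyl group, and $\tilde{w}_0 \in K \cap \Gnc$ is a representative of it.
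\item $V^0$ is the space of $A$-fixed vectors, and $V^G$ the space of $G$-fixed vectors.
\end{itemize}
We give $V$ a Euclidean structure in which $K$ acts by orthogonal maps and the $(-1)$-eigenspace of~$\theta$ by symmetric maps. We write $H := G \ltimes V$, we denote by $\ell: H \to G$ the linear part, and by $\tau_v$ the translation by~$v$.

\subsection{Statement of main result}

\begin{definition}
A vector $v \in V$ is \emph{odd} if it is fixed by~$MA$ and $\tilde{w}_0 v = -v$. The odd vectors form an $S$-invariant subspace. We call $\Lambda \subset \fs^*$ the (possibly empty) set of weights of~$\fs$ in this subspace.
\end{definition}

Since $w_0$ acts on $V^L$ as an involution, condition~\eqref{eq:star} says precisely that $0 \in \Lambda$.

\begin{mainthm}
The following statements are equivalent.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Some subgroup of $G \ltimes V$ with linear part Zariski-dense in~$G$ acts properly discontinuously on~$V$.
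\item Some nonabelian free subgroup of $G \ltimes V$ with linear part Zariski-dense in~$G$ acts properly discontinuously on~$V$.
\item At least one of the following holds:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $0 \in \Lambda$;
\item $V^G \neq 0$, and there exist $\lambda_1, \lambda_2 \in \Lambda$ and $Y \in \fs$ with $\lambda_1(Y) > 0 > \lambda_2(Y)$.
\end{enumerate}
\end{enumerate}
\end{mainthm}

Case~(b) cannot occur if $\fs = 0$ or if $\rho$ is irreducible. So we obtain in particular Smilga's conjecture.

\begin{corollary}
Suppose that $G$ is semisimple or that $\rho$ is irreducible. Then $G \ltimes V$ has a subgroup with Zariski-dense linear part acting properly on~$V$ if and only if $w_0$ acts nontrivially on~$V^L$.
\end{corollary}

For split semisimple groups, the irreducible representations satisfying~\eqref{eq:star} have been listed by Le Floch and Smilga~\cite{LFS18}.

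\begin{example}~
\begin{enumerate}
\item Let $G = \SL_3(\R)$ act on the sixth symmetric power of~$\R^3$. Then $V^L$ is spanned by $(e_1e_2e_3)^2$, which is fixed by~$\tilde{w}_0$. So (i) fails. This representation is swinging, hence not covered by~\cite{Smi20}.
\item Let $G = \SO^+(n,1)$, with $n \geq 3$, act on the $k$-th symmetric power of~$\R^{n,1}$, with $k \geq 1$. Take a basis $e_+, e_1, \ldots, e_{n-1}, e_-$ of eigenvectors of~$A$, with $e_\pm$ isotropic and the $e_i$ orthonormal. The $L$-fixed vectors are polynomials in $e_+e_-$ and $\sum e_i^2$, so they are fixed by~$\tilde{w}_0$, and (i) fails. Here $V^L \neq V^0$, so \cite{Smi20} does not apply; the case $k = 1$ is in~\cite{AMS11}.
\item Let $G = \SO^+(2,1) \times \R_{>0}$ act on $V = \R^{2,1} \oplus \R^{2,1} \oplus \R$ by
\[(g,t)(x,y,u) = (t\,gx,\; t^{-1}gy,\; u).\]
Then \eqref{eq:star} fails, but (b) holds. So a free group with linear part Zariski-dense in~$G$ acts properly on~$\R^7$. If we delete any one of the three summands, even the trivial one, no such group exists.
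\end{enumerate}
\end{example}

\begin{remark}
The implication (a)~$\Rightarrow$~(ii) is essentially the main theorem of~\cite{Smi22}. The new implications are (i)~$\Rightarrow$~(iii) and (b)~$\Rightarrow$~(ii). Our construction handles (a) and~(b) together, so none of the results of \cite{Smi18, Smi20, Smi22} is used.
\end{remark}

\begin{remark}
If $G'$ were compact, then $H$ would be amenable and would contain no discrete nonabelian free group. This is why we exclude that case.
\end{remark}

\subsection{Strategy of the proof}

Suppose for simplicity that $G$ is semisimple and that \eqref{eq:star} fails. We use the Margulis invariant~\cite{Mar83}, in the vector-valued form due to Smilga. As in \cite{AMS02} and~\cite{Smi20}, the starting point is that $\gamma$ and~$\gamma^{-1}$ then have opposite invariants, so that there are long words whose invariant is bounded. Two obstacles stand between this and the failure of properness.
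\begin{itemize}
\item In a swinging representation, $\gamma$ and $\gamma^{-1}$ do not expand the same weight spaces. A word involving both may be nearly neutral on some nonzero weight space, and translate it by a large amount. We therefore use inversion only once, as a symmetry of a convex cone that records Jordan projections and Margulis invariants together. This cone has nonempty interior. It follows that among the elements of one single generic type, the Margulis invariants are not confined to a half-space.
\item The Margulis invariant ignores the part of $V^0$ that is rotated by~$M$. On that part there is no approximate additivity, since a small error of rotation is magnified by a long translation. So we do not choose our words in advance. We build them one letter at a time, selecting each letter so as to move the current point of~$V^0$ towards the origin.
\end{itemize}

All estimates on products come from an open Bruhat-type cell in the affine group~$H$ itself. This replaces the proximal maps on exterior powers used in~\cite{Smi18, Smi22}.

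Our cone is an affine version of Benoist's limit cone~\cite{Ben97}, and its convexity is proved by his method. Convexity and nonempty interior for spectra of Margulis invariants have been established, for various classes of representations, by Sambarino~\cite{Sam24}. Ghosh~\cite{Gho23} proved convexity results and a properness criterion for Anosov groups in non-swinging representations of split groups. Both papers report related independent work of Kassel and Smilga. We need the joint cone for an arbitrary representation, so we give a direct proof.

\subsection{Plan of the paper}

Section~\ref{sec:prelim} contains algebraic preliminaries, and Section~\ref{sec:products} the estimates on products. Sections \ref{sec:type} and~\ref{sec:steering} deal with the two obstacles just described. In Section~\ref{sec:failure} we prove that (i) implies~(iii). In Section~\ref{sec:construction} we construct proper actions and finish the proof of the Main Theorem.

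\section{Algebraic preliminaries}
\label{sec:prelim}

In this section we decompose~$V$, reduce the problem to subgroups that are Zariski-dense in~$H$, and introduce the open cell.

\subsection{Decomposition of $V$}

Let $\Vo$ be the sum of the irreducible submodules of~$V$ that contain a nonzero odd vector. Let $\Ve$ be the sum of all other nontrivial irreducible submodules. Both are sums of isotypic components, so we have an orthogonal decomposition
\[V = V^G \oplus \Vo \oplus \Ve.\]
The components of an odd vector in a direct sum of submodules are odd. Hence \emph{$\Ve$ contains no nonzero odd vector}. The group $S$ acts by scalars on each irreducible submodule, so $\Vo = \bigoplus_{\lambda \in \Lambda} V_\lambda$, where $V_\lambda$ is a submodule on which $\fs$ acts by~$\lambda$. We put
\[E := V^0 \cap \Ve, \qquad E^t := \{v \in E \mid v \text{ is fixed by } L'\},\]
and we call $\pi_t : V \to E^t$ the orthogonal projection. It commutes with $L$ and with~$\tilde{w}_0$.

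The subgroup $H' := G' \ltimes (\Vo \oplus \Ve)$ is normal in~$H$, with abelian quotient, and its Lie algebra is the derived algebra of $\mathfrak{h} = \mathfrak{g} \oplus V$. So if $\Gamma$ is Zariski-dense in~$H$, then $[\Gamma,\Gamma]$ is a Zariski-dense subgroup of~$H'$. We shall use two homomorphisms that are trivial on~$H'$:
\[\sigma: H \to \fs \qquad\text{and}\qquad \nu: H \to V^G.\]
Here $\exp \sigma(h)$ is the $S$-component of~$\ell(h)$, and $\nu(h)$ is the $V^G$-component of~$h(0)$.

\subsection{Zariski closures}

\begin{lemma}
\label{reduction}
Let $\Gamma \subset H$ be a subgroup with $\ell(\Gamma)$ Zariski-dense in~$G$. After conjugation by a translation, $\Gamma$ is a Zariski-dense subgroup of $G \ltimes V_1$ for some submodule $V_1 \subset V$.
\end{lemma}
\begin{proof}
The Zariski closure of~$\Gamma$ maps onto the algebraic group underlying~$G$. The kernel is an algebraic group of translations normalized by~$\Gamma$, so it is given by a submodule~$V_1$. By the Levi decomposition~\cite{Mos56}, this kernel has a reductive complement defined over~$\R$. By complete reducibility the complement fixes a point of~$V$, which we move to the origin.
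\end{proof}

\subsection{The open cell}
\label{sec:cell}

By a \emph{restricted weight} we mean a weight of~$\fa$ in~$\mathfrak{h}$; this includes the restricted roots. Adapting the terminology of~\cite{Smi18}, we call $X \in \fa^{++}$ \emph{symmetric} if $-w_0X = X$, and \emph{generic} if no nonzero restricted weight vanishes on~$X$. The representation is \emph{swinging} when no vector has both properties.

Fix any $X \in \fa^{++}$. Write $V = V^- \oplus V^= \oplus V^+$ according to the sign of the eigenvalues of~$X$; for generic~$X$ we have $V^= = V^0$. Put
\[U^\pm := N^\pm \ltimes V^\pm, \qquad Z := L \ltimes V^=, \qquad Z' := Z \cap H', \qquad \Omega := \ell^{-1}(N^-LN^+).\]
The groups $U^\pm$ are unipotent and contained in~$H'$. Their Lie algebras $\fu^+$ and~$\fu^-$ are the sums of the positive and of the negative eigenspaces of $\ad X$ in~$\mathfrak{h}$. The group $Z$ centralizes~$X$, so it normalizes~$U^\pm$.

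The big Bruhat cell $N^-LN^+$ is Zariski-open in~$G$, and its three factors are regular functions on it (see \cite{Bor91}, 14.21). An element of~$H$ with linear part $n^-ln^+$ can be written uniquely as
\[n^- \tau_{v^- + v^= + v^+}\, l n^+ = (n^-\tau_{v^-})\,(\tau_{v^=}l)\,(\tau_{l^{-1}v^+}n^+),\]
with $v^\pm \in V^\pm$ and $v^= \in V^=$. Thus $\Omega$ is a Zariski-open neighborhood of~$1$ in~$H$, and every $h \in \Omega$ has a unique decomposition
\[h = p(h)\,\zeta(h)\,q(h), \qquad p(h) \in U^-,\quad \zeta(h) \in Z,\quad q(h) \in U^+.\]
The maps $p$, $\zeta$, $q$ are regular, and they send $\Omega \cap H'$ onto $U^-$, $Z'$, $U^+$ respectively.

Let $h_i = p_iz_iq_i$ (for $i = 1,2$) be two such decompositions, and let $c \in H$. If $q_1cp_2$ lies in~$\Omega$, with decomposition $p'\eps q'$, then so does $h_1ch_2$, with decomposition
\begin{equation}
\label{eq:product}
h_1ch_2 = \big(p_1 \cdot z_1p'z_1^{-1}\big)\,\big(z_1\eps z_2\big)\,\big(z_2^{-1}q'z_2 \cdot q_2\big).
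\end{equation}

\section{Products of contracting maps}
\label{sec:products}

The goal of this section is to show that $\zeta$ is nearly multiplicative on strongly contracting maps, and that it nearly determines their conjugacy class. The vector $X \in \fa^{++}$ is arbitrary.

\subsection{Focused sequences}

Fix a Euclidean norm on~$\mathfrak{h}$. The \emph{contraction strength} of $z \in Z$ is the positive number
\[s(z) := \max\big( \|\Ad(z)|_{\fu^-}\|,\; \|\Ad(z^{-1})|_{\fu^+}\| \big).\]
It is submultiplicative. Let $B^\pm(\delta) \subset U^\pm$ be the exponential of the closed ball of radius~$\delta$ in~$\fu^\pm$. Then $zB^-(\delta)z^{-1} \subset B^-(s(z)\delta)$ and $z^{-1}B^+(\delta)z \subset B^+(s(z)\delta)$.

\begin{definition}
A sequence $(h_j)$ in~$H$ is \emph{focused} if $h_j \in \Omega$ for large~$j$, and
\[p(h_j) \to 1, \qquad q(h_j) \to 1, \qquad s(\zeta(h_j)) \to 0.\]
\end{definition}

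\begin{lemma}
\label{focused_product}
Let $(h_j)$ and $(h'_j)$ be focused, and let $c \in \Omega$. Then $(h_jch'_j)$ is focused, and
$\zeta(h_jch'_j) = \zeta(h_j)\,\eps_j\,\zeta(h'_j)$ with $\eps_j \to \zeta(c)$.
\end{lemma}
\begin{proof}
The elements $q(h_j)\,c\,p(h'_j)$ tend to $c \in \Omega$, so their three factors converge to those of~$c$. Now apply~\eqref{eq:product}.
\end{proof}

\subsection{A semigroup of contracting maps}

Choose $\delta > 0$ so small that, with $B^\pm := B^\pm(\delta)$, every element of $B^+B^-$ lies in~$\Omega$ and its decomposition $p'\eps q'$ satisfies
\begin{equation}
\label{eq:delta}
s(\eps) \leq 2, \qquad p'B^-(\tfrac12) \subset B^-(1), \qquad B^+(\tfrac12)q' \subset B^+(1).
\end{equation}
Let $\cP$ be the set of elements $pzq \in \Omega$ such that
\[s(z) \leq \tfrac14, \qquad p \cdot zB^-(1)z^{-1} \subset B^-, \qquad z^{-1}B^+(1)z \cdot q \subset B^+.\]
Clearly $p(\cP) \subset B^-$ and $q(\cP) \subset B^+$, and every focused sequence eventually lies in~$\cP$.

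\begin{proposition}
\label{semigroup}
The set $\cP$ is a semigroup. For $h_1, h_2 \in \cP$ we have
\begin{equation}
\label{eq:cocycle}
\zeta(h_1h_2) = \zeta\big(h_1p(h_2)\big)\,\zeta(h_2) = \zeta(h_1)\,\eps\,\zeta(h_2),
\end{equation}
where $\eps = \zeta(q(h_1)p(h_2))$ belongs to the compact set $\zeta(B^+B^-)$. If $h$ is a product of $n$ elements of~$\cP$, then $s(\zeta(h)) \leq 2^{-n}$.
\end{proposition}
\begin{proof}
Apply \eqref{eq:product} with $c = 1$. This gives~\eqref{eq:cocycle}, and a decomposition $h_1h_2 = pzq$ with $z = z_1\eps z_2$. We have $s(z) \leq 2s(z_1)s(z_2) \leq \frac12 s(z_2)$. Since $s(\eps z_2) \leq \frac12$, condition~\eqref{eq:delta} gives
\[p \cdot zB^-(1)z^{-1} \;\subset\; p_1 z_1\big(p'B^-(\tfrac12)\big)z_1^{-1} \;\subset\; p_1z_1B^-(1)z_1^{-1} \;\subset\; B^-.\]
The inclusion for~$q$ is symmetric. So $h_1h_2 \in \cP$, and the last assertion follows by induction.
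\end{proof}

\begin{lemma}
\label{straightening}
Let $(h_j)$ be focused. For large~$j$, the map $h_j$ is conjugate by an element of~$H'$ to $\zeta(h_j)\eps_j$, where $\eps_j \in Z'$ and $\eps_j \to 1$.
\end{lemma}
\begin{proof}
Take $j$ so large that $h_j = pzq \in \cP$. For $x \in B^-$, write $qx = p'\eps q'$, so that
\[h_jx = (p \cdot zp'z^{-1})\, z\eps\, q'.\]
The map $x \mapsto p \cdot zp'z^{-1}$ sends $B^-$ continuously into itself. By Brouwer's theorem it has a fixed point~$x$, and for this point $x^{-1}h_jx = z'q'$ with $z' := z\eps$. Since $s(z') \leq \frac12$, the map $y \mapsto z'^{-1}yz' \cdot q'$ sends $B^+(1)$ into itself. A fixed point~$y$ satisfies $y(z'q')y^{-1} = z'$. Finally $\eps = \zeta(q(h_j)x)$ tends to~$1$ as $j \to \infty$, uniformly in $x \in B^-$.
\end{proof}

\section{Choice of a generic type}
\label{sec:type}

\begin{assumption}
\label{dense}
In Sections \ref{sec:type} to~\ref{sec:failure}, $\Gamma$ is a Zariski-dense subgroup of~$H$, and $\Gamma' := [\Gamma,\Gamma]$.
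\end{assumption}

The goal of this section is Proposition~\ref{generic_type}, which finds elements of~$\Gamma'$ of a single generic type whose Margulis invariants lie in no half-space. We first recall these invariants and prove a lemma on analytic functions; we then study the cone.

\subsection{The Margulis invariant}

For $v \in V$, $m \in M \cap G'$ and $Y \in \fa$, set
\[\mu(\tau_v m \exp Y) := (Y, \pi_t(v)).\]
This defines a homomorphism $\mu: L' \ltimes V \to \fa \times E^t$. Let $\gamma \in H'$ be such that $\Jd(\gamma) := \Jd(\ell(\gamma))$ lies in~$\fa^{++}$. Then $\gamma$ is conjugate in $G' \ltimes V$ to some $z = \tau_v m \exp \Jd(\gamma)$. Two such elements~$z$ are conjugate in $L' \ltimes V$, because $L'$ is the centralizer of $\Jd(\gamma)$ in~$G'$. So the formula
\[\mu(z) =: (\Jd(\gamma), \Mg(\gamma))\]
defines a vector $\Mg(\gamma) \in E^t$. It is the $\Ve$-component of the \emph{Margulis invariant} of~\cite{Smi18, Smi22}. Conjugating $z^{-1}$ by~$\tilde{w}_0$, and $z$ by $d \in D$, we get
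\begin{align}
(\Jd, \Mg)(\gamma^{-1}) &= (-w_0\Jd(\gamma),\, -\tilde{w}_0\Mg(\gamma)); \label{eq:inverse} \\
(\Jd, \Mg)(h\gamma h^{-1}) &= (\Jd(\gamma),\, d\Mg(\gamma)) \quad\text{if } h \in H,\ \ell(h) \in G'd. \label{eq:center}
\end{align}

For $X \in \fa^{++}$, let $\fa_X$ be the set of $Y \in \fa$ such that $\omega(X)\omega(Y) > 0$ for every restricted weight~$\omega$ that does not vanish on~$X$. It is an open convex cone with $X \in \fa_X \subset \fa^{++}$. We say that $\gamma \in H'$ is \emph{compatible} with~$X$ if $\Jd(\gamma) \in \fa_X$.

\begin{lemma}
\label{compatible}
Use the open cell attached to~$X$. An element $\gamma \in H'$ is compatible with~$X$ if and only if it is conjugate in~$H'$ to some $z \in Z'$ with $s(z^n) \to 0$. For such a~$z$ we have $\mu(z) = (\Jd(\gamma), \Mg(\gamma))$.
\end{lemma}
\begin{proof}
Let $z = \tau_v m \exp Y \in Z'$. The map $\Ad(\tau_v)$ is trivial on $V^\pm$ and on $\fu^\pm/V^\pm$. So the eigenvalues of $\Ad(z)$ on $\fu^\pm$ have moduli $e^{\omega(Y)}$, where $\omega$ runs through the restricted weights in~$\fu^\pm$. Thus $s(z^n) \to 0$ if and only if $Y \in \fa_X$. This proves the ``if'' part and the last assertion.

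Conversely, a compatible element is conjugate in~$H'$ to some $\tau_v l$ with $l = m\exp Y$ and $Y \in \fa_X$. As $l - \Id$ is invertible on $V^- \oplus V^+$, a further conjugation by a translation brings $v$ into~$V^=$.
\end{proof}

\subsection{A lemma on analytic functions}

Jordan projections are not algebraic functions, so Zariski density does not directly exclude linear relations between $\Jd$ and~$\Mg$. The next lemma gets around this.

\begin{lemma}
\label{analytic}
Let $T$ be an automorphism of~$\R^d$ with spectral radius less than~$1$, and let $\mathcal{D} \subset \R^d$ be Zariski-dense. Let $\Phi$ be real-analytic near~$0$. Suppose that for each $x \in \mathcal{D}$ we have $\Phi(T^nx) = 0$ for all large~$n$. Then $\Phi$ vanishes near~$0$.
\end{lemma}
\begin{proof}
Choose complex linear coordinates $x_1, \ldots, x_d$ that are generalized eigenvectors of $T^*: f \mapsto f \circ T$, with eigenvalues of moduli $r_1, \ldots, r_d \in (0,1)$. Give the monomial $\prod x_i^{k_i}$ the \emph{size} $\prod r_i^{k_i}$. Only finitely many monomials have size above a given positive number. Those of size~$r$ span a $T^*$-invariant space, on which all eigenvalues have modulus~$r$.

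Suppose that the Taylor series of~$\Phi$ is nonzero. Let $r$ be the largest size that occurs in it, and $\Phi_r \neq 0$ the sum of its terms of size~$r$. Choose $r' < r$ larger than every size smaller than~$r$. Taylor's formula of high enough order gives $(\Phi - \Phi_r)(T^nx) = O(r'^n)$ for every~$x$.

Hence, for $x \in \mathcal{D}$, the sequence $u_n := \Phi_r(T^nx)$ is $O(r'^n)$. It satisfies a linear recurrence whose companion matrix~$C$ has all its eigenvalues of modulus~$r$. Running the recurrence backwards gives $|u_0| \leq \|C^{-n}\|\,O(r'^n)$, which tends to~$0$. So the polynomial $\Phi_r$ vanishes on~$\mathcal{D}$, a contradiction.
\end{proof}

\subsection{The joint cone}

We use the following theorem of Benoist (\cite{Ben97}, Theorem~1.2): for a Zariski-dense subgroup of a connected semisimple real linear group, the smallest closed cone containing the Jordan projections of its elements is convex and has nonempty interior.

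For $\ell(\Gamma') \subset G'$, this cone is invariant under~$-w_0$, so its interior contains a symmetric vector $X_0 \in \fa^{++}$. The open cone $\fa_{X_0}$ then contains the Jordan projection of some element of~$\Gamma'$. Let $\cC \subset \fa \times E^t$ be the closure of the union of the rays through the points $(\Jd(\gamma), \Mg(\gamma))$, for $\gamma \in \Gamma'$ compatible with~$X_0$.

\begin{proposition}
\label{cone}
The cone $\cC$ is convex and has nonempty interior in $\fa \times E^t$.
\end{proposition}
\begin{proof}
We use the open cell attached to~$X_0$. By Lemmas \ref{straightening} and~\ref{compatible}, for every focused sequence $(h_j)$ in an $H'$-conjugate of~$\Gamma'$,
\begin{equation}
\label{eq:near_cone}
\operatorname{dist}\big(\mu(\zeta(h_j)),\, \cC\big) \to 0.
\end{equation}

\emph{Convexity.} For $i = 1,2$, let $\gamma_i = \phi_iz_i\phi_i^{-1} \in \Gamma'$ be compatible with~$X_0$, with $z_i$ as in Lemma~\ref{compatible}. By Zariski density there are $\beta, \beta' \in \Gamma'$ such that $c := \phi_1^{-1}\beta\phi_2$ and $c' := \phi_2^{-1}\beta'\phi_1$ lie in~$\Omega$. For positive integers $a$ and~$b$, put
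\[h_j := z_1^{aj}\,c\,z_2^{2bj}\,c'\,z_1^{aj} \in \phi_1^{-1}\Gamma'\phi_1.\]
By Lemma~\ref{focused_product} this sequence is focused, and $\mu(\zeta(h_j)) = 2j(a\mu(z_1) + b\mu(z_2)) + O(1)$. By~\eqref{eq:near_cone} we get $a\mu(z_1) + b\mu(z_2) \in \cC$. Convexity follows.

\emph{Interior.} After conjugating $\Gamma$ by an element of~$H'$, we may suppose that there is $g \in \Gamma' \cap Z'$ with $s(g^n) \to 0$. Let $\chi$ be a linear form vanishing on~$\cC$; we must show that $\chi = 0$. Put $\psi := \chi \circ \mu : Z' \to \R$, so that $\psi(g) = 0$. For $\gamma \in \Gamma' \cap \Omega$, the sequence $(g^j\gamma g^j)$ is focused and $\zeta(g^j\gamma g^j) = g^j\zeta(\gamma)g^j$. So \eqref{eq:near_cone} gives
\begin{equation}
\label{eq:psi}
\psi(\zeta(\gamma)) = 0 \quad\text{for all } \gamma \in \Gamma' \cap \Omega.
\end{equation}

On $\fu^+ \oplus \fu^-$, consider the map $T := \Ad(g^{-1}) \oplus \Ad(g)$, which has spectral radius less than~$1$, and the function
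\[\Phi(x,y) := \psi\big(\zeta(\exp x \exp y)\big),\]
which is analytic near~$0$. The points $(x,y) = (\log q(\gamma_1), \log p(\gamma_2))$, for $\gamma_1, \gamma_2 \in \Gamma' \cap \Omega$, form a Zariski-dense set. For such a point and for large~$n$, formula~\eqref{eq:product} applies to the product of $g^{-n}\gamma_1g^n$ and~$g^n\gamma_2g^{-n}$. Using \eqref{eq:psi} for these two elements and for their product, we get $\Phi(T^n(x,y)) = 0$. By Lemma~\ref{analytic}, $\Phi$ vanishes near~$0$.

Now let $x \neq 0$ lie in the root space of a positive restricted root~$\alpha$, and let $y := \theta x$. Then $[x,y]$ lies in~$\fa$ and is a nonzero multiple of the coroot of~$\alpha$ (\cite{Kna96}, Proposition~6.52). Since $\zeta$ is invariant under $U^-$ on the left and $U^+$ on the right,
\[0 = \Phi(tx,ty) = \psi\big(\zeta(e^{-ty}e^{tx}e^{ty}e^{-tx})\big) = t^2\chi([x,y],0) + O(t^3).\]
The coroots span~$\fa$, so $\chi$ vanishes on $\fa \times 0$. But then $\psi(z) = \chi(0, \pi_t(z(0)))$ is a regular function of~$z$. By \eqref{eq:psi} and Zariski density, $\psi$ vanishes on~$Z'$. As $Z'$ contains the translations by~$E^t$, we get $\chi = 0$.
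\end{proof}

\begin{proposition}
\label{generic_type}
There is a generic $X \in \fa^{++}$ such that $\Gamma'$ contains elements compatible with~$X$, and such that their Margulis invariants generate $E^t$ as a closed convex cone.
\end{proposition}
\begin{proof}
We first show that the closed convex cone
\[\mathcal{N} := \{u \in E^t \mid \langle u, v\rangle \geq 0 \text{ for all } (Y,v) \in \cC\}\]
is zero. It contains no line, since $\cC$ has nonempty interior. Let $D_\Gamma := D \cap G'\ell(\Gamma)$. This group is Zariski-dense in~$D$, because $\ell(\Gamma) \subset G'D_\Gamma$ and $G' \cap D$ is finite. Since $\Gamma$ normalizes~$\Gamma'$, formula~\eqref{eq:center} shows that $\mathcal{N}$ is invariant under the transposes of the elements of~$D_\Gamma$. Since $X_0$ is symmetric, we have $-w_0\fa_{X_0} = \fa_{X_0}$, and \eqref{eq:inverse} shows that $\mathcal{N}$ is also invariant under the orthogonal involution $-\tilde{w}_0$ of~$E^t$.

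These maps commute. If $\mathcal{N} \neq 0$, they have a common eigenvector $u \in \mathcal{N}$. Indeed, each of them has an eigenvector in~$\mathcal{N}$ by the Perron--Frobenius theorem; if one of them is not scalar, we intersect $\mathcal{N}$ with the corresponding eigenspace and use induction on the dimension. The eigenvalues are positive, so $\tilde{w}_0u = -u$. By Zariski density, and because $\rho(D)$ is stable under transposition, the line $\R u$ is $D$-invariant. The compact torus of~$D$ therefore fixes~$u$. Together with~$L'$, this torus generates~$MA$. So $u$ is a nonzero odd vector of~$\Ve$, which is impossible.

Thus $\mathcal{N} = 0$, which means that the projection of~$\cC$ is dense in~$E^t$. The projection of the interior of~$\cC$ is then dense and convex, hence equal to~$E^t$. So $\cC$ has an interior point of the form $(X,0)$. Necessarily $X \in \fa^{++}$, and after a small perturbation $X$ is generic.

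The open cone $\fa_X \times E^t$ meets~$\cC$. So does the open cone $\fa_X \times \{v \mid \langle u,v \rangle > 0\}$, for each nonzero $u \in E^t$. By definition of~$\cC$, each of them contains a point $(\Jd(\gamma), \Mg(\gamma))$ with $\gamma \in \Gamma'$. The proposition follows by the Hahn--Banach theorem.
\end{proof}

\section{Steering in the neutral space}
\label{sec:steering}

In this section and the next, we use the open cell attached to the generic vector~$X$ of Proposition~\ref{generic_type}. Thus $Z = L \ltimes V^0$. After conjugating $\Gamma$ by an element of~$H'$, we may fix
\[g \in \Gamma' \cap Z' \quad\text{with}\quad s(g^n) \to 0.\]
The group $Z$ acts affinely on~$E$ by $\tau_vl \cdot y := ly + \operatorname{pr}_E(v)$, where $\operatorname{pr}_E$ is the orthogonal projection. The subgroup $Z'$ acts by isometries; we write $r(z) \in \Orth(E)$ for the linear part of $z \in Z'$. By the same formula, $Z'$ acts by isometries on every $L'$-invariant subspace of~$E$.

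Our goal is to show that a finite set of letters suffices to pull any point of~$E$ back towards the origin.

\begin{proposition}
\label{steering}
There are a finite set $F \subset \Gamma' \cap \cP$ and constants $R, c > 0$ with the following property. For every $y \in E$ with $\|y\| \geq R$, there is $f \in F$ such that
\[\|\zeta(fp) \cdot y\| \leq \|y\| - c \quad\text{for all } p \in B^-.\]
\end{proposition}

\subsection{A criterion for steering}

\begin{lemma}
\label{steering_criterion}
Let $E_1 \subset E$ be an $L'$-invariant subspace, and consider the action of~$Z'$ on~$E_1$. Suppose that for every unit vector $u \in E_1$, there is a focused sequence $(f_j)$ in~$\Gamma'$ such that the points $y_j := \zeta(f_j)^{-1} \cdot 0 \in E_1$ satisfy
\[\liminf_{j \to \infty} \frac{\langle y_j, u\rangle}{1 + \|y_j\|} > 0.\]
Then there are a finite set $F \subset \Gamma' \cap \cP$ and $R, c > 0$ such that, for every $y \in E_1$ with $\|y\| \geq R$, some $f^-, f^+ \in F$ satisfy
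\[\|\zeta(f^-p) \cdot y\| \leq \|y\| - c \quad\text{and}\quad \|\zeta(f^+p) \cdot y\| \geq \|y\| + c \qquad\text{for all } p \in B^-.\]
\end{lemma}
\begin{proof}
By compactness of the unit sphere, there are finitely many focused sequences, a number $\kappa > 0$ and an index~$j_0$ such that, for each~$u$, one of these sequences satisfies $\langle y_j,u\rangle \geq \kappa(1+\|y_j\|)$ for all $j \geq j_0$.

We have $\zeta(f_jp) = \zeta(f_j)\eps$, where $\eps = \zeta(q(f_j)p)$ tends to~$1$ uniformly in $p \in B^-$. Fix $j \geq j_0$ so large that, for each of our sequences and all $p \in B^-$, we have $f_j \in \cP$, $\|\eps \cdot 0\| \leq \kappa/4$ and $\|r(\eps) - \Id\| \leq \kappa/4$. Let $F$ be the set of the $j$-th terms.

The points $b := \zeta(f_jp)^{-1} \cdot 0 = \eps^{-1} \cdot y_j$ satisfy $\|b - y_j\| \leq \frac{\kappa}{4}(1+\|y_j\|)$, and they range over a bounded set. So for $y = \|y\|u$ we have, uniformly,
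\[\|\zeta(f_jp) \cdot y\| = \|y - b\| = \|y\| - \langle b,u\rangle + O(\|y\|^{-1}).\]
The sequence attached to~$u$ gives $\langle b,u\rangle \geq 3\kappa/4$, and the one attached to~$-u$ gives $\langle b,u\rangle \leq -3\kappa/4$. Take $c = \kappa/2$ and $R$ large.
\end{proof}

\subsection{Asymptotic vectors}

Let $M_\Gamma \subset \Orth(E)$ be the closure of the semigroup generated by the maps $r(\zeta(\gamma))^{-1}$, for $\gamma \in \Gamma' \cap \Omega$. A closed subsemigroup of a compact group is a group, so $M_\Gamma$ is a compact group. Since $\zeta(\Gamma' \cap \Omega)$ is Zariski-dense in~$Z'$, the groups $M_\Gamma$ and~$L'$ have the same fixed vectors and the same invariant subspaces in~$E$. In particular, averaging over~$M_\Gamma$ is the projection~$\pi_t$.

\begin{lemma}
\label{invariant_cones}
Let $\cW \subset E$ be an $M_\Gamma$-invariant closed convex cone. Then $\pi_t(\cW) \subset \cW$. If $\pi_t(\cW)$ is a vector subspace, then $\cW$ is an $L'$-invariant vector subspace.
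\end{lemma}
\begin{proof}
The first assertion follows by averaging. For the second, let $\chi$ be a linear form that is nonnegative on~$\cW$. It vanishes on the subspace~$\pi_t(\cW)$. So for $v \in \cW$, the nonnegative continuous function $m \mapsto \chi(mv)$ on~$M_\Gamma$ has mean zero, whence $\chi(v) = 0$. By the Hahn--Banach theorem, $\cW$ is a subspace.
\end{proof}

Call $v \in E$ \emph{asymptotic} if there are a focused sequence $(f_j)$ in~$\Gamma'$ and numbers $T_j \to +\infty$ such that $T_j^{-1}\,(\zeta(f_j)^{-1} \cdot 0) \to v$.

\begin{lemma}
\label{asymptotic}
The closed convex cone $\cW$ generated by the asymptotic vectors is all of~$E$.
\end{lemma}
\begin{proof}
We begin with two observations. First, for an isometry $z$ of a Euclidean space, $j^{-1}(z^{-j} \cdot 0)$ converges to minus the projection of $z \cdot 0$ to the fixed space of the linear part of~$z$. If this limit is zero, then $z$ has a fixed point.

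Second, suppose that $z_j \in Z'$, $T_j \to +\infty$ and $T_j^{-1}(z_j^{-1} \cdot 0) \to v$. We can choose integers $k_j \to \infty$ such that $k_j = o(T_j)$ and $r(g)^{k_j} \to \Id$. Then for any convergent sequences $\eps_j \to \eps$ and $\eps'_j \to \eps'$ in~$Z'$,
\begin{equation}
\label{eq:padding}
T_j^{-1}\Big(\big(g^{k_j}\eps'_j\,z_j\,\eps_jg^{k_j}\big)^{-1} \cdot 0\Big) \longrightarrow r(\eps)^{-1}v,
\end{equation}
since the point in the outer brackets is $r(g)^{-k_j}r(\eps_j)^{-1}(z_j^{-1} \cdot 0) + O(k_j)$. Below, $(k_j)$ always denotes such a sequence.

\emph{Step 1: $\cW$ is $M_\Gamma$-invariant.} Let $v$ be asymptotic, with sequence~$(f_j)$, and let $\gamma \in \Gamma' \cap \Omega$. Apply Lemma~\ref{focused_product} twice, and then~\eqref{eq:padding}, to the sequence $g^{k_j}f_j\gamma g^{k_j}$. This shows that $r(\zeta(\gamma))^{-1}v$ is asymptotic.

\emph{Step 2: $\cW$ is an $L'$-invariant subspace containing~$E^t$.} Let $\gamma = \phi z\phi^{-1} \in \Gamma'$ be compatible with~$X$, with $z$ as in Lemma~\ref{compatible}. The limit $v$ of $j^{-1}(z^{-j} \cdot 0)$ satisfies $\pi_t(v) = -\Mg(\gamma)$. Choose $\beta, \beta' \in \Gamma'$ such that $\beta'\phi$ and $\phi^{-1}\beta$ lie in~$\Omega$. The sequence
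\[g^{k_j}\beta'\gamma^j\beta g^{k_j} = g^{k_j}\,(\beta'\phi)\,z^j\,(\phi^{-1}\beta)\,g^{k_j}\]
lies in~$\Gamma'$ and is focused by Lemma~\ref{focused_product}. By~\eqref{eq:padding}, the vector $r(\zeta(\phi^{-1}\beta))^{-1}v$ is asymptotic. Its image under~$\pi_t$ is $-\Mg(\gamma)$, which therefore lies in~$\cW$ by Lemma~\ref{invariant_cones}. Proposition~\ref{generic_type} now gives $E^t \subset \cW$, and we conclude by Lemma~\ref{invariant_cones} again.

\emph{Step 3: $\cW = E$.} Otherwise, choose an irreducible $L'$-submodule $E_1 \neq 0$ of~$E$ orthogonal to~$\cW$. The limit of $j^{-1}(g^{-j} \cdot 0)$ is asymptotic, so its component in~$E_1$ is zero. Hence $g$ has a fixed point in~$E_1$, and there are $n_j \to \infty$ such that $g^{n_j}$ tends to the identity on~$E_1$.

Let $\mathcal{I}$ be the set of isometries of~$E_1$ that are limits of $\zeta(f_j)^{-1}$ for some focused sequence $(f_j)$ in~$\Gamma'$. It is a semigroup by Lemma~\ref{focused_product}. For each $\gamma \in \Gamma' \cap \Omega$ it contains the isometry induced by $\zeta(\gamma)^{-1}$, as we see by taking $f_j = g^{n_j}\gamma g^{n_j}$. Let $\mathcal{K}$ be the closed convex hull of $\mathcal{I} \cdot 0$. Every element of~$\mathcal{I}$ maps $\mathcal{K}$ into itself.

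If $\mathcal{K}$ were bounded, the center of the smallest ball containing it would be fixed by~$\mathcal{I}$, hence by the Zariski-dense subset $\zeta(\Gamma' \cap \Omega)$ of~$Z'$. This is impossible, since $Z'$ contains all translations of~$E_1$. So the recession cone $\{v \mid \mathcal{K} + v \subset \mathcal{K}\}$ is nonzero. It is $M_\Gamma$-invariant and orthogonal to~$E^t$. By Lemma~\ref{invariant_cones} and irreducibility, it equals~$E_1$. Thus $\mathcal{K} = E_1$: for every unit vector $u \in E_1$, some point of $\mathcal{I} \cdot 0$ has positive scalar product with~$u$.

So Lemma~\ref{steering_criterion} applies to~$E_1$, and we use it to move \emph{away} from the origin. Pick $\gamma_1 \in F$ and $y \in E_1$ with $\|\zeta(\gamma_1) \cdot y\| \geq R$. Define $\gamma_{j+1} := f^+\gamma_j \in \Gamma' \cap \cP$, where $f^+$ is the letter attached to the point $\zeta(\gamma_j) \cdot y$. By~\eqref{eq:cocycle}, the norm of this point increases by at least~$c$ at each step. So for the action on~$E_1$,
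\[\|\zeta(\gamma_j)^{-1} \cdot 0\| = \|\zeta(\gamma_j) \cdot 0\| \geq c(j-1) - \|y\|.\]
For the action on~$E$ we have $\zeta(\gamma_j)^{-1} \cdot 0 = O(j)$, because $\zeta(\gamma_j)$ is a product of $j$ isometries from a compact set. So a subsequence of $j^{-1}(\zeta(\gamma_j)^{-1} \cdot 0)$ converges in~$E$ to a vector $v \notin \cW$. Since $\gamma_j \in \cP$, the sequence $g^{k_j}\gamma_jg^{k_j}$ is focused, with middle factor $g^{k_j}\zeta(\gamma_j)g^{k_j}$. By~\eqref{eq:padding}, $v$ is asymptotic. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{steering}]
By Lemma~\ref{asymptotic}, for every unit vector $u \in E$ there is an asymptotic vector~$v$ with $\langle v,u\rangle > 0$. The corresponding focused sequences satisfy the hypothesis of Lemma~\ref{steering_criterion} with $E_1 = E$.
\end{proof}

\section{Failure of properness}
\label{sec:failure}

We can now control long words on~$\Ve$. It remains to control them at the same time on $\Vo$ and~$V^G$, and this is where condition~(iii) of the Main Theorem enters.

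\begin{proposition}
\label{not_proper}
Under Assumption~\ref{dense}, if neither \textnormal{(a)} nor \textnormal{(b)} holds, then $\Gamma$ does not act properly on~$V$.
\end{proposition}
\begin{proof}
\emph{Two additional letters.} Each $\lambda \in \Lambda$ is nonzero, since (a) fails. So the equation $\lambda(\sigma(h)) = 0$, which is equivalent to $\det(\ell(h)|_{V_\lambda}) = 1$, defines a proper Zariski-closed subset of~$H$. We may therefore choose $t \in \Gamma$ with $t, t^{-1} \in \Omega$ and $\lambda(\sigma(t)) \neq 0$ for all $\lambda \in \Lambda$. If $V^G \neq 0$, these numbers all have the same sign, since (b) fails. In that case we arrange that they are positive, replacing $t$ by~$t^{-1}$ if necessary.

By Lemma~\ref{focused_product} we may fix $k$ so large that $\gamma_0 := g^k$ and $t_\pm := g^kt^{\pm1}g^k$ lie in~$\cP$. Take $F$, $R$ and~$c$ from Proposition~\ref{steering}, and enlarge $R$ so that $\|\zeta(\gamma_0) \cdot 0\| \leq R$ in~$E$.

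\emph{The words.} Let $\gamma \in \cP$ satisfy $\|\zeta(\gamma) \cdot 0\| \leq R$. By~\eqref{eq:cocycle}, $\|\zeta(t_\pm\gamma) \cdot 0\|$ is bounded independently of~$\gamma$. As long as this norm exceeds~$R$, we can decrease it by~$c$ by multiplying on the left by an element of~$F$. So there is $N$, independent of~$\gamma$, such that for each sign, $\|\zeta(ft_\pm\gamma) \cdot 0\| \leq R$ for some product~$f$ of at most $N$ elements of~$F$.

Let $n \geq 1$. If $V^G = 0$, put $m := n$ and $\eta_1 = \cdots = \eta_n := +1$. If $V^G \neq 0$, put $m := 2n$, with $\eta_i := +1$ for $i \leq n$ and $\eta_i := -1$ for $i > n$. The previous paragraph gives elements
\[\gamma_i = f_i\,t_{\eta_i}\,\gamma_{i-1} \in \Gamma \cap \cP \qquad (1 \leq i \leq m)\]
such that $z_i := \zeta(\gamma_i)$ satisfies $\|z_i \cdot 0\| \leq R$ in~$E$. By~\eqref{eq:cocycle} we have $z_i = d_iz_{i-1}$, where $d_i$ lies in a compact subset of~$Z$ independent of $i$ and~$n$. Since $\sigma$ and~$\nu$ vanish on~$H'$, which contains $U^\pm$, $F$ and~$g$, we have
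\[\sigma(d_i) = \eta_i\sigma(t), \qquad \nu(d_i) = \eta_i\nu(t).\]

\emph{A bounded point with bounded image.} We claim that there is $x \in V^0$ such that $x$ and $z_m(x)$ are bounded independently of~$n$. The group $Z = L \ltimes V^0$ preserves~$V^0$, and acts separately on each factor of
\[V^0 = V^G \oplus E \oplus \bigoplus_{\lambda \in \Lambda}(V^0 \cap V_\lambda).\]
So we may choose $x$ one component at a time. On~$E$ we take~$0$. On~$V^G$ we also take~$0$, since $\nu(z_m) = 0$. On $V^0 \cap V_\lambda$, the map $d_i$ is a similarity of ratio~$\kappa^{\eta_i}$ with bounded translation part, where $\kappa := e^{\lambda(\sigma(t))} \neq 1$. Summing geometric series in this factor, we find:
\begin{itemize}
\item if $V^G = 0$ and $\kappa < 1$, then $z_m(0)$ is bounded, and we take the component~$0$;
\item if $V^G = 0$ and $\kappa > 1$, then $z_m^{-1}(0)$ is bounded, and we take the component~$z_m^{-1}(0)$;
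\item if $V^G \neq 0$, then $\kappa > 1$ and $z_n(0) = O(\kappa^n)$. So $\|z_{2n}(0)\| \leq \kappa^{-n}\|z_n(0)\| + O(1)$ is bounded, and we take the component~$0$.
\end{itemize}
This proves the claim.

\emph{Conclusion.} Write $\gamma_m = pz_mq$, with $p \in B^-$ and $q \in B^+$. Then $\gamma_m$ sends $q^{-1}(x)$ to $p(z_m(x))$, and both points lie in a compact set independent of~$n$. By Proposition~\ref{semigroup} we have $0 < s(z_m) \leq 2^{-n}$. So as $n$ varies we obtain infinitely many distinct elements of~$\Gamma$, and the action is not proper.
\end{proof}

\section{Construction of the group}
\label{sec:construction}

We now build the proper actions. As in \cite{Mar83} and~\cite{Smi18, Smi22}, we use a Schottky group in which every generator, and every inverse of a generator, translates along the same odd vector. In case~(b) these translations are rescaled by the center as we read a word. With two weights of opposite signs they cannot shrink in both directions at once, and the fixed vector keeps track of the total rescaling.

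\begin{proposition}
\label{construction}
If \textnormal{(a)} or \textnormal{(b)} holds, then some nonabelian free subgroup of~$H$ with Zariski-dense linear part acts properly on~$V$.
\end{proposition}
\begin{proof}
Fix any symmetric $X_0 \in \fa^{++}$, and use the open cell attached to it.

\emph{Choice of vectors.} In case~(b), let $v_1, v_2$ be odd unit vectors of weights $\lambda_1, \lambda_2$, and let $e \in V^G$ be nonzero. In case~(a), put $\lambda_1 = \lambda_2 := 0$ and $e := 0$, let $v_1 = v_2$ be an odd unit vector of weight~$0$, and take any $Y \in \fs$. In both cases we move $Y$ slightly, off a countable union of hyperplanes, so that $\exp(2Y)$ generates a Zariski-dense subgroup of~$S$.

Put $\xi_i := \langle v_i, \cdot\,\rangle$ for $i = 1,2$. Then $\xi_i(v_1+v_2) \geq 1$. Since $v_i$ is fixed by~$MA$,
\begin{equation}
\label{eq:xi}
\xi_i(z(x)) = e^{\lambda_i(\sigma(z))}\,\xi_i(x) + \xi_i(z(0)) \qquad\text{for all } z \in Z,\ x \in V.
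\end{equation}

\emph{The generators.} Let $k_0 := \dim \Gnc$. Choose $b_1, \ldots, b_k \in Z$ as follows. The first $k_0$ are trivial. The elements $b_{k_0+1}, \ldots, b_{k-1}$ lie in~$\Gc$, and their squares generate a dense subgroup of~$\Gc$. The last one is $b_k := \exp(Y)\tau_e$. All of them commute with~$\Gnc$.

Next choose $\phi_1, \ldots, \phi_k \in \Gnc$, and put $\phi_{-a} := \phi_a\tilde{w}_0$ and $b_{-a} := b_a^{-1}$ for $1 \leq a \leq k$. We require that:
\begin{itemize}
\item the vectors $\Ad(\phi_a)X_0$, for $1 \leq a \leq k_0$, span the Lie algebra of~$\Gnc$;
\item $c_{aa'} := \phi_a^{-1}\phi_{a'}$ lies in~$\Omega$ for all $a, a' \in \{\pm1, \ldots, \pm k\}$ with $a' \neq -a$.
\end{itemize}
These are finitely many nonempty Zariski-open conditions on $\Gnc^k$, so they can be met simultaneously. (The first is nonempty because $X_0$ has a nonzero component in each noncompact simple factor.) For parameters $R, T > 0$, put $v := R(v_1+v_2)$ and
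\[h_a := \tau_v\exp(TX_0)\,b_a\,\tau_v \in Z, \qquad g_a := \phi_ah_a^2\phi_a^{-1}.\]
As $\tilde{w}_0$ negates both $v$ and~$X_0$, we have $\tilde{w}_0h_{-a}\tilde{w}_0^{-1} = h_a^{-1}$. Hence $g_{-a} = g_a^{-1}$.

\emph{Zariski density.} We have $\ell(g_a) = \exp(2T\Ad(\phi_a)X_0)\,\ell(b_a)^2$. For $1 \leq a \leq k_0$ this element is hyperbolic, so the Zariski closure of the group it generates contains $\exp(\R\Ad(\phi_a)X_0)$. Thus the Zariski closure of the group generated by all the $\ell(g_a)$ contains~$\Gnc$. It then contains every $\ell(b_a)^2$, hence $\Gc$ and~$S$.

\emph{Choice of $R$ and~$T$.} Consider the elements of~$Z$ of the form
\begin{equation}
\label{eq:blocks}
d = h_a\,\zeta(c_{aa'})\,h_{a'}\,\eps, \qquad a' \neq -a,\quad \eps \in \zeta(B^+B^-).
\end{equation}
By~\eqref{eq:xi}, each factor acts on the coordinate~$\xi_i$ by an increasing affine map. The factors $\exp(TX_0)$ act trivially, the four factors $\tau_v$ translate by at least~$R$, and the other factors range over a compact set independent of $R$ and~$T$. So we may fix $R$ so large that, for all~$T$ and all such~$d$,
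\begin{equation}
\label{eq:positive}
\xi_1(d(0)) \geq 1 \quad\text{and}\quad \xi_2(d(0)) \geq 1.
\end{equation}
Note also that $(\sigma(d), \nu(d))$ is an integer multiple of~$(Y,e)$, since only the factors $b_{\pm k}$ contribute to it.

As $T \to \infty$ we have $s(h_a) \to 0$. By Lemma~\ref{focused_product}, we may fix $T$ so large that $u_{aa'} := h_ac_{aa'}h_{a'}$ lies in~$\cP$ whenever $a' \neq -a$. Note that $\zeta(u_{aa'}) = h_a\zeta(c_{aa'})h_{a'}$.

\emph{Properness.} A reduced word of length $n+1 \geq 2$ can be written
\[\gamma = g_{a_0} \cdots g_{a_n} = \phi_{a_0}h_{a_0}\,\big(u_{a_0a_1} \cdots u_{a_{n-1}a_n}\big)\,h_{a_n}\phi_{a_n}^{-1}.\]
By Proposition~\ref{semigroup}, the middle product equals $pzq$ with $p \in B^-$, $q \in B^+$ and $z = d_1 \cdots d_n$, where each $d_j$ has the form~\eqref{eq:blocks}. Write $(\sigma,\nu)(d_1 \cdots d_j) = m_j(Y,e)$, with $m_j \in \mathbb{Z}$ and $m_0 = 0$. By \eqref{eq:xi} and~\eqref{eq:positive},
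\[\xi_i(z(x)) \geq e^{m_n\lambda_i(Y)}\xi_i(x) + \sum_{j=0}^{n-1}e^{m_j\lambda_i(Y)}.\]
For each~$j$, at least one of $m_j\lambda_1(Y)$ and $m_j\lambda_2(Y)$ is nonnegative. Adding the inequalities for $i = 1$ and $i = 2$, we get
\begin{equation}
\label{eq:length}
n \leq \sum_{i=1}^{2}\Big(\xi_i(z(x)) - e^{m_n\lambda_i(Y)}\xi_i(x)\Big) \qquad\text{for all } x \in V.
\end{equation}

Now let $Q \subset V$ be compact, and suppose that $\gamma Q$ meets~$Q$. Then there is $x$ such that $x$ and~$z(x)$ lie in a compact set depending only on~$Q$. In case~(b), the $V^G$-component of $z(x) - x$ is~$m_ne$, so $m_n$ is bounded. In case~(a) we have $\lambda_i = 0$. Either way, \eqref{eq:length} bounds $n$ in terms of~$Q$.

So only finitely many reduced words~$\gamma$ satisfy $\gamma Q \cap Q \neq \emptyset$. In particular the homomorphism to~$H$ from the free group of rank~$k$ has finite kernel, so it is injective. Its image is the required group.
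\end{proof}

\begin{proof}[Proof of Main Theorem]
The implication (iii)~$\Rightarrow$~(ii) is Proposition~\ref{construction}, and (ii)~$\Rightarrow$~(i) is trivial.

Suppose that $\Gamma$ is as in~(i). By Lemma~\ref{reduction}, we may assume that $\Gamma$ is Zariski-dense in $G \ltimes V_1$ for some submodule $V_1 \subset V$. It acts properly on the closed invariant subset~$V_1$. By Proposition~\ref{not_proper} applied to~$V_1$, this submodule satisfies (a) or~(b). Both conditions pass from a submodule to~$V$, so (iii) holds.
\end{proof}

\end{document}
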